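\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\pl}{\mathrm{pl}(L)}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title[Relaxation time of the dilute Lennard--Jones gas]{Diffusive Relaxation of Langevin Dynamics for the Dilute Lennard--Jones Gas in the Thermodynamic Limit}
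\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

A basic experiment in molecular dynamics places $N$ atoms in a periodic box of side $L$, lets them interact through a Lennard--Jones potential switched off beyond a cutoff radius, and couples them to a Langevin thermostat. The run samples the Boltzmann measure only if it lasts longer than the relaxation time of the dynamics. Simulations are enlarged at fixed density $N/L^d$, so one needs to know how the relaxation time grows in this limit.

For fixed $N$, convergence to equilibrium is well understood. Conrad and Grothaus \cite{CG} proved convergence of time averages for singular potentials. Cooke, Herzog, Mattingly, McKinley and Schmidler \cite{CHMMS} proved geometric ergodicity for two particles on a line, and named the passage to many particles as a main remaining problem. Exponential convergence for each finite $N$ was then obtained in weighted total variation \cite{HM,LM}, in weighted $H^1$ \cite{BGH} and in $L^2$ \cite{CHSG,CGP}. These results do not control the rate for large $N$. For particles in a confining well, Baudoin, Gordina and Herzog \cite{BGH} bound the relaxation time by the larger of a power of $N$ and a local Poincar\'e constant, and leave open whether that constant grows polynomially. The same obstacle is pointed out in \cite{CHSG}.

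Bounds with the right dependence on $N$ are known in other settings. They include mean-field scalings, with regular forces \cite{GLWZ} or, for the overdamped dynamics, Coulomb forces \cite{BM,Ro}. They also include lattice gases \cite{LY,MST}, and continuum gases in which particles are created, destroyed or moved by jumps \cite{BCC,BCDP,GJ,KMM}. A Langevin particle must instead make its way past the others. This is a real restriction even at low density: hard disks have locally jammed configurations at arbitrarily small density \cite{Ka}, and a spectral gap is sensitive to traps however rare they are.

In this paper we prove that, at every temperature and every sufficiently small fixed density, the $L^2$ relaxation time of the experiment described above is of order $L^2$. The upper and lower bounds match, and the constants do not depend on $N$ or $L$. The potential keeps its $r^{-12}$ singularity and its attractive well, and it is not rescaled with $N$. To our knowledge no polynomial bound was previously known in this regime, for either the Langevin dynamics or its overdamped version.

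The proof has two parts. The first is a hypocoercive estimate with constants independent of $N$, valid at all densities. It uses H\'erau's time-dependent functional \cite{He} with multipliers, as in \cite{Vi,CGMZ}, but gives each particle its own multiplier. It reduces the problem to a weighted Poincar\'e inequality for the Gibbs measure. The second and larger part is the proof of that inequality. As in Lyapunov proofs of Poincar\'e inequalities \cite{BBCG}, we treat the center of configuration space and its complement separately. The new point is to show that compressed structures and droplets of every size and shape decay faster than the diffusive rate $L^{-2}$.

Section~\ref{sec:model} defines the model and Section~\ref{sec:main} states the results. Section~\ref{sec:overview} explains the argument and introduces an approximate dynamics and the center of space. In Section~\ref{sec:cons} we deduce the main results from two estimates, which are proved in Section~\ref{sec:proofs}. Section~\ref{sec:concl} discusses what is not covered. The Appendix contains a coupling argument and the construction of a family of test functions.

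\section{A Model Problem}\label{sec:model}

Let $d\ge2$ and $\T=(\R/L\mathbb{Z})^d$. For $q\in\T^N$ let $r_{ij}$ be the distance between $q_i$ and $q_j$, and set
\[
U(q)=\sum_{i<j}\varphi(r_{ij}).
\]
We take the cutoff radius as the unit of length. Throughout, $\varphi\in C^\infty(0,\infty)$ vanishes on $[1,\infty)$, and for some $b_0>0$ and $s>3d$,
\begin{equation}\label{eq:phi}
\varphi^{(k)}(r)=(1+o(1))\,\frac{d^k}{dr^k}\big(b_0r^{-s}\big)\quad\text{as }r\to0,\qquad k=0,1,2,3.
\end{equation}
There is no condition on the sign of $\varphi$ or the depth of its wells. For $d=2,3$ this covers the $12$--$6$ Lennard--Jones potential multiplied by any smooth switching function.

At temperature $T>0$ and friction $\gamma>0$, the Langevin dynamics is
\begin{equation}\label{eq:sde}
dq_i=p_i\,dt,\qquad dp_i=-\nabla_iU(q)\,dt-\gamma p_i\,dt+\sqrt{2\gamma T}\,dB_i ,
\end{equation}
with independent Brownian motions $B_i$ in $\R^d$. The energy $|p|^2/2+U$ has compact sublevel sets and drift at most $\gamma TdN$. Hence solutions started at finite energy are global and avoid collisions. We write $\cP_t$ for the Markov semigroup. It preserves the probability measure
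\[
\mu(dq\,dp)\propto e^{-(|p|^2/2+U(q))/T}\,dq\,dp,
\]
whose position marginal is $\nu(dq)=\mathcal Z^{-1}e^{-U(q)/T}dq$. The density of the gas is $\rho=N/L^d$.

\section{The periodic gas: main results}\label{sec:main}

\begin{theorem}\label{thm:main}
There are $\rho_0=\rho_0(d,\varphi,T)>0$ and $c=c(d,\varphi,T,\gamma)>0$ such that, whenever $1\le N\le\rho_0L^d$,
\begin{equation}\label{eq:main}
\|\cP_tf-\mu(f)\|_{L^2(\mu)}\le2e^{-ct/L^2}\|f-\mu(f)\|_{L^2(\mu)}
\end{equation}
for all $f\in L^2(\mu)$ and $t\ge0$. The scale $L^2$ is optimal: the operator norm of $\cP_t-\mu$ on $L^2(\mu)$ is at least $1/2$ for $t\le\gamma L^2/(8\pi^2T)$.
\end{theorem}

The observable $f$ need not be symmetric in the particles. The main step is a Poincar\'e inequality in which each particle is slowed down according to the stiffness of its surroundings. Set
\[
\kappa_i(q)=1+\sum_{j\ne i:\,r_{ij}\le2}r_{ij}^{-s-2},\qquad
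\cE(f)=\sum_{i=1}^N\nu\big(\kappa_i^{-1}|\nabla_if|^2\big).
\]

\begin{theorem}\label{thm:PI}
There are $\rho_0,C>0$, depending only on $d,\varphi,T$, such that for $1\le N\le\rho_0L^d$ and all $f\in C^1(\T^N)$,
\[
\Var_\nu(f)\le CL^2\,\cE(f).
\]
\end{theorem}

Since $\kappa_i\ge1$, the overdamped Langevin dynamics has spectral gap at least $cL^{-2}$. Testing with the first Fourier mode of $q_1$ shows that this order is also optimal.

\begin{corollary}\label{cor:mix}
In the setting of Theorem~\ref{thm:main}, for every probability density $h$ with respect to $\mu$ and every $f\in L^2(\mu)$,
\begin{gather*}
\|(h\mu)\cP_t-\mu\|_{\mathrm{TV}}\le2e^{-ct/L^2}\|h\|_{L^2(\mu)},\\
\E_\mu\Big|\frac1t\int_0^tf(q_u,p_u)\,du-\mu(f)\Big|^2\le\frac{4L^2}{ct}\Var_\mu(f).
\end{gather*}
\end{corollary}

The first bound is dual to \eqref{eq:main}, and the second follows by integrating the autocorrelation. For example, start the particles uniformly in prescribed unit balls at mutual distance at least one, with Maxwellian momenta. Then $h\le(CL^d)^N$ by \eqref{eq:P3} below. At fixed density in three dimensions, the whole configuration is therefore close to equilibrium in total variation after time $O(N^{5/3}\log N)$.

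\section{The Poincar\'e inequality: Overview}\label{sec:overview}

\subsection{Heuristics and motivating discussion}

A typical dilute configuration consists of small clusters. If clusters could dissolve instantly into particles placed anywhere in the box, equilibrium would be reached at rate one. Carrying out such moves by continuous motion should cost a factor $L^2$. We prove this on a set of configurations which we call the center of space.

Outside the center there may be crystalline droplets, or compressed walls and wires winding around the torus. Their interiors may move very slowly. However, we need only show that they decay at a rate much larger than $L^{-2}$. This leaves room to lose a small power of $L$, and hence to cross energy barriers of height $\varepsilon\log L$. On the other hand, an anomaly of volume $\log L$ is already so unlikely that it typically occurs nowhere in the box. We can therefore work at the single length scale $(\log L)^{1/d}$, and only where an anomalous region meets the dilute gas.

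Two mechanisms act there. The first is \emph{decompression}. Compressed matter next to dilute gas loses energy under an expansion towards the gas, unless its stress is carried in the transverse directions. In that case it loses energy by buckling. One random deformation covers both cases. The second is \emph{evaporation}. Once the local energy is $O(\log L)$, a fixed fraction of the particles in a crowded region can be extracted over low barriers and carried to an almost empty region, with a gain in entropy. This uses one route at a time, so its cost is about $L$ rather than $L^2$.

\subsection{Notation and packing estimates}

Rescaling $p$ and $t$ replaces $(\varphi,\gamma,T)$ by $(\varphi/T,\gamma/\sqrt T,1)$, so from now on $T=1$. Constants $c,C$ may depend on $d$, $\varphi$ and parameters already fixed, but never on $N$ or $L$. The symbol $\pl$ denotes a quantity bounded by $C(\log L)^C$. Unless stated otherwise, $\rho$ is assumed small in terms of all other parameters. Since $N\ge1$, this forces $L$ to be large.

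Partition $\T$ into $\lceil L\rceil^d$ congruent cubes $Q_z$, called \emph{cells}. Their centers $z$ are \emph{sites} and form a grid $\G$. An \emph{animal} is a set of sites which is connected when touching cells are declared adjacent. We identify it with the union of its cells and write $|A|$ for its number of sites. There is $\Lambda=\Lambda(d)$ such that at most $e^{(\Lambda-1)k}$ animals of size $k$ contain a given site. \emph{Paths} in $\G$ use nearest-neighbor steps.

For a configuration with any finite number of particles, $n(A)$ is the number of particles in a set $A$. Put $\ell=(\log L)^{1/d}$, $R=20d$ and
\[
a_i=1\wedge\min_{j\ne i}r_{ij},\qquad e_z=\sum_{i:\,q_i\in B(z,R)}a_i^{-s}.
\]
The local energy $e_z$ cannot increase when a particle is removed. A configuration is \emph{$K$-calm} if $e_z\le K\log L$ for all $z$.

We use three elementary estimates. First, if $\alpha>d$ and $\beta>0$ is a function which varies by bounded factors over bounded distances, then
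\begin{equation}\label{eq:P1}
\sum_i\beta(q_i)\sum_{j\ne i:\,r_{ij}\le8}r_{ij}^{-\alpha}\le C\sum_i\beta(q_i)a_i^{-\alpha}.
\end{equation}
To see this, charge each pair to the member with the smaller $a_i$, and note that the particles with $a_j\ge a_i$ are $a_i$-separated. Second, if a set of diameter $r\le2R$ contains $n\ge2$ particles, then summing over them,
\begin{equation}\label{eq:P2}
\sum a_i^{-s}\ge c\,n^{1+s/d}r^{-s}.
\end{equation}
Indeed the balls $B(q_i,a_i/2)$ are disjoint, so $\sum a_i^d\le Cr^d$, and Jensen's inequality applies. Third, every configuration of $n$ particles satisfies the superstability bound
\begin{equation}\label{eq:P3}
U\ge c_*\sum_ia_i^{-s}-Cn
\end{equation}
with $c_*>0$. This follows from $\varphi\ge cr^{-s}-C$ on $(0,1]$ and \eqref{eq:P2}, since there are at most $C\sum_zn(Q_z)^2$ interacting pairs.

\subsection{The approximate dynamics}

Link two particles if their distance is at most one. The connected components are \emph{clusters}, and a cluster of size one is a \emph{monomer}. Distinct clusters do not interact.

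To \emph{dissolve} a cluster of $q$ with label set $I$, choose new positions for its particles in order of label. Each is uniform among the points at distance greater than one from all $N$ old positions and from the new positions already chosen. The resulting configuration $q'$ has monomers at the new positions. Their joint density $\pi(q'_I|q)$ is at most $(2/L^d)^{|I|}$.

Let $J(dq,dq')$ be the measure obtained by drawing $q$ from $\nu$ and summing the law of $q'$ over all clusters of $q$. Define
\[
\cD(f;\cG)=\int\one_\cG(q)\,(f(q)-f(q'))^2\,J(dq,dq'),\qquad\cD(f)=\cD(f;\T^N).
\]
This is the Dirichlet form of a $\nu$-reversible jump process in which every cluster dissolves at rate one. In the reverse move, called \emph{formation}, a set $I$ of $k\ge1$ monomers of $q'$ becomes a cluster at positions $q_I$. Its rate is
\begin{equation}\label{eq:form}
e^{-U(q_I)}\pi(q'_I|q)\one\{I\text{ is a cluster of }q\}\,dq_I
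\le\Big(\frac2{L^d}\Big)^ke^{-U(q_I)}\one\{q_I\text{ connected}\}\,dq_I .
\end{equation}
The right side is translation invariant. By \eqref{eq:P3} and Cayley's formula its mass is at most $C^kk^{k-2}L^{-d(k-1)}$. Summed over all $k$-sets $I$ containing a given label, this mass is at most
\begin{equation}\label{eq:rate}
C(C\rho)^{k-1}.
\end{equation}
If the new cluster, taken by itself, is required not to be $K$-calm, then \eqref{eq:P3} improves this bound by a factor $L^{-c_*K}$.

The process is a conservative analogue of the loss networks of \cite{FFG}. A coupling in the spirit of \cite{KMM}, given in the Appendix, shows that it has a uniform gap.

\begin{lemma}\label{lem:gap}
For small $\rho$ and all bounded measurable $f$, $\Var_\nu(f)\le12\,\cD(f)$.
\end{lemma}

\subsection{Definition of the center of space}

Given $\delta\in(0,1)$, we measure the crowding near a site $z$ by
\[
H_z=\max\big\{(n(A)-\delta|A|)_+:\ A\ni z\text{ an animal},\ |A|\le(\log L)^2\big\}.
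\]
Adding a particle increases $H_z$ by at most one, and only if the particle is within distance $C(\log L)^2$ of $z$.

\begin{definition}
For $\lambda\ge1$ set
\[
Y_\lambda=\frac1{|\G|}\sum_{z\in\G}e^{\lambda H_z},\qquad
\cG(K,\lambda,\tau)=\{q:\ q\text{ is $K$-calm and }Y_\lambda(q)\le\tau\}.
\]
\end{definition}

\section{Consequences of the estimates on the center and its complement}\label{sec:cons}

We now reduce the main results to the following two theorems. In both, $f\in C^1(\T^N)$.

\begin{theorem}\label{thm:escape}
There is $K_0=K_0(d,\varphi)$ with the following property. Given $\delta$ and $\lambda$, if $\rho$ is small enough then for all $20\le\tau\le L$,
\[
\nu\big(\one_{\cG(K_0,\lambda,\tau)^c}f^2\big)\le\frac{20}\tau\,\nu(f^2)+CL^{6/5}\cE(f).
\]
\end{theorem}

\begin{theorem}\label{thm:compare}
There are $\delta$ and $\lambda$, depending only on $d$, with the following property. Given $K,\tau\ge1$, if $\rho$ is small enough then
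\[
\cD\big(f;\cG(K,\lambda,\tau)\big)\le CL^2\cE(f).
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:PI}]
Take $\delta,\lambda$ from Theorem~\ref{thm:compare}, $\tau=160$ and $K_1=K_0\vee((d+1)/c_*)$. Let $\chi=\chi_1\chi_2$, where $\chi_1=1\wedge(2-Y_\lambda/\tau)_+$ and $\chi_2$ is the indicator that every cluster, taken by itself, is $K_1$-calm. Then $\chi=1$ on $\cG(K_0,\lambda,\tau)$. Only boundedly many clusters meet a ball of radius $R$, so $\chi$ vanishes outside $\cG(CK_1,\lambda,2\tau)$. Lemma~\ref{lem:gap} and Theorem~\ref{thm:compare} give
\begin{equation}\label{eq:ims}
\Var_\nu(\chi f)\le12\,\cD(\chi f)\le CL^2\cE(f)+24\,\nu(\Gamma f^2),
\end{equation}
where $\Gamma(q')$ is the integral of $(\chi(q)-\chi(q'))^2$ against the rates of formation from $q'$.

By the remark after \eqref{eq:rate}, the formations that change $\chi_2$ have total rate at most $CNL^{-d-1}\le C/L$. Consider next a formation of size $k$ that changes $\chi_1$. It changes each $H_z$ by at most $k$, so $Y_\lambda(q')\le2\tau e^{\lambda k}$. In particular each cell contains at most $C(k+\log L)$ particles of $q'$. Set
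\[
u(y)=\frac1{|\G|}\sum_{z:\,|z-y|\le C(\log L)^2}e^{\lambda H_z(q')} .
\]
Then
\[
|Y_\lambda(q)-Y_\lambda(q')|\le e^{\lambda k}\sum_{i\in I}\big(u(q_i)+u(q_i')\big),\qquad
\sum_{i=1}^Nu(q'_i)+\int_\T u\le\pl\,ke^{\lambda k}.
\]
Use \eqref{eq:rate} for the terms $u(q_i')$, and \eqref{eq:rate} with translation invariance for the terms $u(q_i)$. Summing over $k$ gives
\[
\Gamma\le C/L+\pl\,(1\wedge\sup u).
\]
If $Y_{(d+2)\lambda}(q')\le L$, then $e^{\lambda H_z}\le L$ for all $z$, and so $\sup u\le\pl L^{1-d}$. Theorem~\ref{thm:escape} with parameters $(d+2)\lambda$ and $L$ therefore yields
\[
\nu(\Gamma f^2)\le\pl\big(L^{-1}\nu(f^2)+L^{6/5}\cE(f)\big).
\]
Now let $\nu(f)=0$. By \eqref{eq:ims} and a second use of Theorem~\ref{thm:escape},
\[
\nu(f^2)\le2\Var_\nu(\chi f)+2\nu\big((1-\chi)^2f^2\big)\le CL^2\cE(f)+\Big(\frac14+\frac{\pl}L\Big)\nu(f^2).
\]
The last term can be absorbed into the left side.
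\end{proof}

The passage to the Langevin dynamics needs no assumption on the density.

\begin{lemma}\label{lem:kinetic}
Let $N\ge1$ and $L\ge10$ be arbitrary. If $\Var_\nu(f)\le C_P\cE(f)$ on $C^1(\T^N)$, then
\[
\Var_\mu(\cP_1f)\le C(1+C_P)\big(\Var_\mu(f)-\Var_\mu(\cP_1f)\big)
\]
for all $f\in L^2(\mu)$, with $C=C(d,\varphi,\gamma)$.
\end{lemma}

\begin{proof}
By density we may take $f$ smooth with compact support. Let $\zeta$ be smooth, constant near zero, with $1\vee r\le\zeta(r)\le2$ on $[0,2]$ and $\zeta(r)=r$ for $r\ge2$. Put $\varphi_\varepsilon(r)=\varphi(\varepsilon\zeta(r/\varepsilon))$. For small $\varepsilon$ we have $\varphi_\varepsilon\le\varphi$, and the Hessian of $\varphi_\varepsilon(|q_i-q_j|)$ is bounded by $Ck_{ij}$, where $k_{ij}=r_{ij}^{-s-2}\one\{r_{ij}\le1\}$. Let $U_\varepsilon,\mathcal Z_\varepsilon,\mu_\varepsilon,\cP^\varepsilon_t$ be the corresponding objects. The function $f_t=\cP^\varepsilon_tf$ has bounded derivatives of all orders in $(q,p)$ for $t\le1$, which justifies the calculations below.

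\emph{The multipliers.} Put $\kappa_i^0=1+\sum_{j\ne i}k_{ij}$ and
\[
\vartheta_i(q)=\inf_{q'\in\T^N}\big\{\kappa_i^0(q')^{-1/4}+|q-q'|\big\}.
\]
This function is $1$-Lipschitz for the Euclidean distance on $\T^N$, and
\begin{equation}\label{eq:theta}
c/\kappa_i\le\vartheta_i^4\le1/\kappa_i^0 .
\end{equation}
For the lower bound, if $|q-q'|\le a_i/4$ then $\kappa_i^0(q')\le2^{s+2}\kappa_i(q)$. Otherwise we use $a_i\ge\kappa_i^{-1/(s+2)}\ge\kappa_i^{-1/4}$.

Next, for all $V\in(\R^d)^N$,
\begin{equation}\label{eq:hess}
\sum_i\vartheta_i^8\,|(\nabla^2U_\varepsilon\,V)_i|^2\le C\sum_i|V_i|^2 .
\end{equation}
Indeed $k_{ij}$ is a nonincreasing function of $r_{ij}$. Hence $\sum_{j\ne i}k_{ij}|V_j|/\kappa_i^0$ is at most twice the centered maximal function of $|V|$ at $q_i$, taken for the measure $\sum_j\delta_{q_j}$ over radii at most one. By the Besicovitch covering theorem, the centered maximal operator of any Radon measure is bounded on $L^2$ by a constant depending only on $d$ \cite[Theorem~2.19]{Ma}.

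\emph{The functional.} Let $V_i=\nabla_{p_i}f_t$, $X_i=\nabla_{q_i}f_t$ and $u_i=t\vartheta_i^2$, for $t\le1$. Then $\partial_tu_i\le1$ and $|\nabla_qu_i|\le2u_i^{1/2}$. If $\mathcal L$ is the regularized generator,
\[
\partial_tV=\mathcal LV+X-\gamma V,\qquad\partial_tX=\mathcal LX-\nabla^2U_\varepsilon\,V .
\]
For a Lipschitz weight $w(q)$, Gaussian integration by parts gives
\[
\mu_\varepsilon(w\mathcal LF)=-\mu_\varepsilon\big((p\cdot\nabla_qw)F\big)=-\mu_\varepsilon(\nabla_qw\cdot\nabla_pF).
\]
Define
\begin{gather*}
I_1=\sum_i\mu_\varepsilon(u_i|V_i|^2),\quad I_2=-\sum_i\mu_\varepsilon(u_i^2V_i\cdot X_i),\quad I_3=\sum_i\mu_\varepsilon(u_i^3|X_i|^2),\\
v^2=\sum_i\mu_\varepsilon(|V_i|^2),\qquad x^2=\sum_i\mu_\varepsilon(u_i^2|X_i|^2),\\
\tilde v^2=\sum_i\mu_\varepsilon(u_i|\nabla_pV_i|^2),\qquad\tilde x^2=\sum_i\mu_\varepsilon(u_i^3|\nabla_pX_i|^2).
\end{gather*}
The identities above, \eqref{eq:hess} and the Cauchy--Schwarz inequality give
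\begin{align*}
I_1'&\le-2\gamma\tilde v^2+C(v^2+v\tilde v+vx),\\
I_2'&\le-x^2+C(v^2+vx+\tilde vx+v\tilde x+\tilde v\tilde x),\\
I_3'&\le-2\gamma\tilde x^2+C(x^2+x\tilde x+vx).
\end{align*}
Choose $A_2$ large and then $A_1\ge A_2^2$ large. The functional $A_1I_1+A_2I_2+I_3$ is then nonnegative, vanishes at $t=0$, and has derivative at most $-x^2+Cv^2$. Since $\frac d{dt}\mu_\varepsilon(f_t^2)=-2\gamma v^2$,
\[
\int_0^1(v^2+x^2)\,dt\le C\big(\mu_\varepsilon(f^2)-\mu_\varepsilon(f_1^2)\big).
\]
Tensorize the assumed inequality with the Gaussian Poincar\'e inequality, and use \eqref{eq:theta} and $\mu\le(\mathcal Z_\varepsilon/\mathcal Z)\mu_\varepsilon$. This gives
\[
t^2\Var_\mu(f_t)\le C(1+C_P)(\mathcal Z_\varepsilon/\mathcal Z)(v^2+x^2).
\]
The two dynamics agree until some $r_{ij}$ reaches $2\varepsilon$, so $f_t\to\cP_tf$ boundedly and almost everywhere as $\varepsilon\to0$. Integrate in $t$, pass to the limit, and use that $\Var_\mu(\cP_tf)$ is nonincreasing.
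\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:PI} and Lemma~\ref{lem:kinetic} show that $\cP_1$ contracts variances by a factor $(1+c/L^2)^{-1}$. Iterating gives \eqref{eq:main}.

For optimality let $f=\sqrt2\cos(2\pi q_1^{(1)}/L)$, where $q_1^{(1)}$ is the first coordinate of $q_1$. It has mean zero and norm one. For the regularized dynamics,
\[
\frac d{dt}\mu_\varepsilon(ff_t)=-\mu_\varepsilon(\nabla_qf\cdot\nabla_pf_t)\ge-\frac{2\pi}Lv,\qquad\int_0^\infty v^2\,dt\le\frac1{2\gamma}.
\]
In the limit, $\mu(f\cP_tf)\ge1-(2\pi/L)\sqrt{t/(2\gamma)}$. Undoing the rescaling replaces $t/\gamma$ by $Tt/\gamma$.
\end{proof}

\section{Proof of Theorem~\ref{thm:escape} and Theorem~\ref{thm:compare}}\label{sec:proofs}

\subsection{Decompression}

For $\delta_0,K_0>0$, let $\cH$ be the set of configurations for which some site $z$ satisfies
\[
n(B(z,\ell))\le\delta_0\ell^d\qquad\text{and}\qquad\sum_{q_i\in B(z,10\ell)}a_i^{-s}>K_0\ell^d .
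\]

\begin{lemma}\label{lem:decomp}
There are $\delta_0,K_0$, depending only on $d$ and $\varphi$, such that for small $\rho$,
\[
\nu(\one_\cH f^2)\le L\,\cE(f)+L^{-2}\nu(f^2).
\]
\end{lemma}

The deformation used in the proof is built from the test functions of the next lemma, which is proved in the Appendix. They combine a radial barrier with a solution of the Monge--Amp\`ere equation. Both devices are familiar from the study of adjoint solutions of elliptic equations \cite{FS}. Put
\[
\theta=\frac{2d}{s+d}<\frac12,\qquad\theta'=\frac\theta{1-\theta}<1 .
\]
In this subsection $m$ is a large parameter. The constants $c,C$ do not depend on $m$, while $c_m,C_m$ may.

\begin{lemma}\label{lem:test}
Let $m$ be large, and then $\delta_0$ small and $L$ large. Let $D$ be a union of at most $\delta_0\ell^d$ cells meeting $B(z,\ell)$. There are smooth functions $\Phi$ and $\Psi>0$ on $\T$, and a smooth field $\M$ of nonzero nonnegative symmetric matrices, such that:
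\begin{enumerate}
\item[(a)] $\M-2m\Psi\,\mathrm{Id}\le\ell^2\nabla^2\Phi\le\M$;
\item[(b)] $\tr\M\ge cm^2\Psi$ on $D$ and outside $B(z,\ell)$;
\item[(c)] $\Psi\le C$, $\Psi(y)\le e^{|y-y'|}\Psi(y')$ and $\M(y)\le e^{|y-y'|}\M(y')$;
\item[(d)] $c_m\le\Psi(y)(1+|y-z|/\ell)^{m+2}\le C_m$ and $\ell|\nabla\Phi|\le C_m\Psi^{3/4}$;
\item[(e)] $\int_\T\Psi^{-\theta'}(\Psi+\tr\M)\le C_m\ell^d$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:decomp}]
Fix $m,z,D$. A subscript $i$ on a field means evaluation at $q_i$. Put
\[
E(q)=\sum_i\Psi_ia_i^{-s}.
\]
Let $\cX$ be the set of $q$ such that $E(q)\ge K\ell^d$ and all particles in $B(z,\ell)$ lie in $D$. We will choose $t_0$ small depending on $m$, and then $K$ large.

\emph{Step 1: the deformation.} Let $\sigma=\Psi^{1/2}\M/\tr\M$. By (c), $|\sigma|+|\nabla\sigma|\le C\Psi^{1/2}$. Also $\tr\sigma^2\ge\Psi/d$, and (b) gives
\begin{equation}\label{eq:Msigma}
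\M_i\ge cm^2\sigma_i^2\qquad\text{for all $i$, if }q\in\cX.
\end{equation}
Let $\xi_1,\dots,\xi_N$ be independent uniform unit vectors and $Z_i(q)=a_i\sigma_i\xi_i$. For $0\le t\le t_0$ define
\[
q_i'=q_i+tZ_i(q),\qquad(\cT_tq)_i=q_i'+t^2m^{-3/2}\ell^2\nabla\Phi(q_i').
\]

The field $Z$ is $C$-Lipschitz for the norm $\max_i|\cdot|$. Hence $q\mapsto q'$ is a bi-Lipschitz bijection of $\T^N$. It changes each $r_{ij}$ by a factor $1+O(t)$. For almost every $q$, the $i$th block row of $\nabla Z$ has at most two nonzero blocks, each of size at most $C\Psi_i^{1/2}$. The sum of the squared moduli of the eigenvalues is at most the squared Hilbert--Schmidt norm, so
\[
\log\det(\mathrm{Id}+t\nabla Z)\ge t\tr\nabla Z-Ct^2\sum_i\Psi_i .
\]
By (a), the second map acts on each particle with a symmetric derivative which is at least $1-Ct^2\Psi\ge1/2$. It is thus a diffeomorphism, and it shrinks distances by at most a factor two. Set
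\[
G_t(q)=U(q)-U(\cT_tq)+\log\det\nabla\cT_t(q).
\]
Then $\cT_t$ maps the measure $e^{G_t}\nu$ to $\nu$.

\emph{Step 2: the gain.} We claim that for almost every $q\in\cX$, with probability at least $c_m$ over $\xi$,
\begin{equation}\label{eq:gain}
G_t(q)\ge c_0t^2E(q)-\tfrac1{10}\log L\qquad\text{for all }t\le t_0,
\end{equation}
where $c_0>0$ does not depend on $t_0$ or $K$.

Only pairs with $r=r_{ij}\le3$ contribute to the energy. For such a pair let $u=(q_i-q_j)/r$ and $w=(Z_i-Z_j)/r$, so that $|w|\le C\Psi_i^{1/2}$. Let $r',u'$ be the distance and direction after the first map, and $r''$ the final distance. Taylor's formula gives
\begin{align*}
\varphi(r')-\varphi(r)={}&tr\varphi'(r)\,u\cdot w+\frac{t^2}2\Big[\big(r^2\varphi''(r)-r\varphi'(r)\big)(u\cdot w)^2+r\varphi'(r)|w|^2\Big]\\
&+O(t^3\Psi_ir^{-s}).
\end{align*}
By \eqref{eq:phi}, the bracket is at most $r^{-s}\big(C(u\cdot w)^2-c|w|^2\big)+C\Psi_i$. The negative term expresses buckling.

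For the second map, integrate (a) along the segment from $q_j'$ to $q_i'$ and use (c) and \eqref{eq:Msigma}. This gives
\[
r''\ge r'\Big(1+t^2\big[cm^{1/2}(|\sigma_iu'|^2+|\sigma_ju'|^2)-Cm^{-1/2}\Psi_i\big]\Big).
\]
Write $\varphi=\varphi_0+\varphi_1$, where both terms are smooth and vanish on $[1,\infty)$, $\varphi_0$ is nonincreasing, and $\varphi_1$ is constant near zero. By monotonicity and Taylor's formula,
\begin{align*}
\varphi_0(r'')-\varphi_0(r')\le{}&t^2r^{-s}\big[-cm^{1/2}(|\sigma_iu|^2+|\sigma_ju|^2)+Cm^{-1/2}\Psi_i\big]\\
&+C_mt^2\Psi_i+C_mt^3\Psi_ir^{-s}.
\end{align*}
Since $\varphi_1$ is bounded and Lipschitz, $|\varphi_1(r'')-\varphi_1(r')|\le C\beta_i$, where $\beta=1\wedge t^2(\Psi+\tr\M)$. Note that $t^2\Psi\le\beta$. Summing over pairs and using \eqref{eq:P1}, we obtain
\begin{equation}\label{eq:expand}
-G_t\le tF_1(\xi)+t^2F_2(\xi)+C_mt^3E+C_m\sum_{x\in\G}\beta(x)n(Q_x)^2 .
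\end{equation}
Here $F_1$ is linear in $\xi$ and independent of $t$, and
\[
F_2=\sum_{r_{ij}\le3}r^{-s}\Big[C(u\cdot w)^2-c|w|^2-cm^{1/2}(|\sigma_iu|^2+|\sigma_ju|^2)+Cm^{-1/2}\Psi_i\Big].
\]

Since $a_i,a_j\le r$,
\[
\E(u\cdot w)^2\le|\sigma_iu|^2+|\sigma_ju|^2,\qquad\E|w|^2\ge\frac{a_i^2\Psi_i+a_j^2\Psi_j}{d^2r^2}.
\]
For large $m$, the third term of $F_2$ therefore cancels the mean of the first. Keeping only nearest neighbors, the mean of the second term is at most $-c\sum_{a_i<1}\Psi_ia_i^{-s}$. The particles with $a_i=1$ are $1$-separated, so this is at most $-c(E-C_m\ell^d)$. The fourth term is at most $Cm^{-1/2}E$ by \eqref{eq:P1}. Thus $\E F_2\le-4c_0E$ for $m$ and then $K$ large.

As $|F_2|\le C_mE$, we have $F_2\le-2c_0E$ with probability at least $2c_m$. By the symmetry $\xi\mapsto-\xi$, this holds together with $F_1\le0$ with probability at least $c_m$.

It remains to bound the last term of \eqref{eq:expand}. By \eqref{eq:P2}, $\sum_x\Psi(x)n(Q_x)^{2/\theta}\le CE$. H\"older's inequality, $\beta\le1$ and (e) give
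\begin{align*}
\sum_x\beta(x)n(Q_x)^2&\le CE^\theta\Big(\sum_x\Psi(x)^{-\theta'}\beta(x)\Big)^{1-\theta}\le C_mE^\theta(t^2\ell^d)^{1-\theta}\\
&=C_m(E/\ell^d)^{2\theta-1}(t^2E)^{1-\theta}\ell^{d\theta}\le C_mK^{2\theta-1}(t^2E+\log L).
\end{align*}
Since $\theta<1/2$, \eqref{eq:gain} follows for $t_0$ small and $K$ large. We also require $c_0t_0^2K\ge5d$.

\emph{Step 3: the cost of the deformation.} By (c) and (e), $\tr\M\le C_m\ell^d$. With (d) this gives
\[
|\partial_t(\cT_tq)_i|^2\le\pl\,(a_i^2\Psi_i+t^2\Psi_i^{3/2}).
\]
Distances shrink by at most a factor four under $\cT_t$. Moreover
\[
\sum_i\Psi_i^{3/2}a_i^{-s-2}\le CE^{1+2/s}\le CE^2.
\]
Hence, by \eqref{eq:P1}, the bound
\begin{equation}\label{eq:speed}
\sum_i\frac{\kappa_i(\cT_tq)}{\eta((\cT_tq)_i)}\,|\partial_t(\cT_tq)_i|^2\le\pl\,E\,(1+t^2E)
\end{equation}
holds on $\cX$ with $\eta=1$.

More generally, let $\cX'\subset\cX$ and $\eta:\T\to(0,1]$ be such that \eqref{eq:speed} holds on $\cX'$. Put $\Gamma_\eta=\sum_i\eta(q_i)\kappa_i^{-1}|\nabla_if|^2$. We claim that
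\begin{equation}\label{eq:local}
\nu(\one_{\cX'}f^2)\le L^{1/5}\nu(\Gamma_\eta)+L^{-3d}\nu(f^2).
\end{equation}
Fix $\xi$, and let $\cX_\xi\subset\cX'$ be the set where \eqref{eq:gain} holds. On it $G_{t_0}\ge4d\log L$, so
\[
\nu\big(\one_{\cX_\xi}(f\circ\cT_{t_0})^2\big)\le L^{-4d}\nu(f^2).
\]
Let $\omega_k(t)=2^{k/2}\exp(-c_0t^22^{k-1})$. If $q\in\cX_\xi$ and $2^k\le E(q)<2^{k+1}$, then the Cauchy--Schwarz inequality in $i$ and $t$, with \eqref{eq:gain} and \eqref{eq:speed}, gives
\[
|f(q)-f(\cT_{t_0}q)|^2\le\pl L^{1/10}\int_0^{t_0}\omega_k(t)\,e^{G_t(q)}\,\Gamma_\eta(\cT_tq)\,dt .
\]
Integrate against $\nu$, change variables and sum over $k$. For $t\le1/L$ we have $E(\cT_tq)/E(q)\in[1/2,2]$, so the image lies in $\{2^{k-1}\le E<2^{k+2}\}$. These sets have bounded overlap, and $\int\omega_k\le C$. For $t\ge1/L$ we use $\sum_k\omega_k(t)\le C/t$. The total is at most $\pl L^{1/10}\nu(\Gamma_\eta)$. Averaging over $\xi$ proves \eqref{eq:local}.

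\emph{Step 4: summation.} We use two exponents: $m_1$, large enough for the steps above, and $m_2\gg m_1$. Take $\delta_0$ small enough for both, and so that there are at most $L^{1/10}$ choices of $D$ for each $z$. Let
\[
\cH_1=\{\max_ia_i^{-s}\ge L^{m_1+4}\}.
\]
For small $\rho$, at least half of all sites satisfy $n(B(z,\ell))\le\delta_0\ell^d$. By (d), a configuration in $\cH_1$ belongs to $\cX(m_1,z,D)$ for each such $z$ and a suitable $D$. Sum \eqref{eq:local} with $\eta=1$ over $D$ and \emph{average} over $z$:
\[
\nu(\one_{\cH_1}f^2)\le2L^{3/10}\cE(f)+2L^{1/10-3d}\nu(f^2).
\]

For $K_0$ large, (d) shows that each $q\in\cH\setminus\cH_1$ belongs to some $\cX'=\cX(m_2,z,D)\setminus\cH_1$. Take $\eta=1$ on $B(z,L^{1/(10d)})$ and $\eta=L^{-d}$ elsewhere. The map $\cT_t$ moves particles by at most $C_m\ell$. So a particle with $\eta((\cT_tq)_i)\ne1$ has $\Psi_i\le L^{-m_2/(20d)}$, while its $\kappa_i$ is bounded by a power of $L$ that does not depend on $m_2$. Thus \eqref{eq:speed} holds on $\cX'$ if $m_2$ is large. At any point, the sum of $\eta$ over $z$ is at most $CL^{1/10}$. Summing \eqref{eq:local} over $z$ and $D$ gives
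\[
\nu(\one_{\cH\setminus\cH_1}f^2)\le CL^{2/5}\cE(f)+CL^{1/10-2d}\nu(f^2).\qedhere
\]
\end{proof}

\subsection{Moving one particle}

Let $\omega$ be a configuration, and let $\omega+y$ be $\omega$ with a particle added at $y$. Put
\[
W(y)=\sum_{x\in\omega}\varphi(|y-x|),
\]
and let $\kappa(y)$ be the value of $\kappa_i$ for the added particle. For $g\in C^1(\T)$ define
\[
\cJ(g)=\int_\T\kappa^{-1}|\nabla g|^2e^{-W}dy,
\]
and let $\cJ_z(g)$ be the same integral over $B(z,R)$. If $\omega$ lists all particles but the $i$th and $g(y)=f(\omega+y)$, then
\begin{equation}\label{eq:slice}
\cE(f)=\mathcal Z^{-1}\sum_i\int e^{-U(\omega)}\cJ(g)\,d\omega .
\end{equation}

We next define a robust lower bound for the number of weakly bound particles. The counting is a variant of Basuev's \cite{Ba}. Divide each cell into a fixed number of congruent \emph{boxes} of small diameter $\alpha$. For a box $\square$, let $n^+(\square)$ count the particles in the boxes at distance at most $2$ from $\square$. There are $M_0\le C\alpha^{-d}$ such boxes. The \emph{surplus} of a union of boxes $A$ is
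\[
S(A)=\sum_{\square\subset A}\Big(n(\square)-\frac{n^+(\square)}{2M_0}\Big)_+ .
\]
It changes by at most one when a particle is added, and
\begin{equation}\label{eq:surplus}
S(A)\ge n(A)-\tfrac12\,n\big(\{y:\dist(y,A)\le2+\alpha\}\big).
\end{equation}
If $S(\square)>0$, a particle within distance $\alpha$ of $\square$ has interaction energy at least
\[
c(n(\square)-1)\alpha^{-s}-CM_0n(\square)
\]
with the other particles. Since $s>d$, we can fix the subdivision so that this is at least $-C_0$, with $C_0=C_0(d,\varphi)\geq0$.

Given $K\ge1$, Lemma~\ref{lem:move} below fixes a length $b_*=C_K(\log L)^{-1/s}$. Let $\mathbf e$ be the first coordinate vector. A particle at $y$ is \emph{loose} if its interaction energy is at least $-C_0$ and no particle $x$ satisfies both $|x-y|\le b_*$ and $(x-y)\cdot\mathbf e>0$. Monomers are loose.

\begin{lemma}\label{lem:move}
Given $K$, one can choose $C_K$ so that the following holds for large $L$. Call a point \emph{clear} if its distance from $\omega$ is at least $b_*/2$. When $e_z(\omega)\le K\log L$, let $g_z$ be the mean of $g$ over the clear points of $Q_z$.
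\begin{enumerate}
\item[(a)] If $z,z'$ are nearest neighbors with $e_z(\omega),e_{z'}(\omega)\le K\log L$, then $|g_z-g_{z'}|^2\le L^{1/10}\cJ_z(g)$.
\item[(b)] Let $\Omega_z$ be the set of $y\in Q_z$ which are loose in $\omega+y$ and satisfy $e_z(\omega+y)\le K\log L$. Then $\int_{\Omega_z}|g-g_z|^2e^{-W}\le L^{1/10}\cJ_z(g)$.
\item[(c)] If a configuration has $e_z\le K\log L$ on a set of sites $A$, then it has at least $cS(A)$ loose particles in $A^+$, the union of the cells equal to or touching a cell of $A$. In particular, every nonempty $K$-calm configuration has a loose particle.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b=(M/\log L)^{1/s}$ with $M$ large, and suppose $e_z(\omega)\le K\log L$. By \eqref{eq:P2}, a ball of radius $b$ in $B(z,R)$ contains at most $C(KM)^{d/(s+d)}$ particles. Hence for $y\in B(z,R-3)$ and a suitable $M=M(K)$,
\begin{equation}\label{eq:barrier}
\sum_{x\in\omega:\,|x-y|\ge b}|\varphi(|x-y|)|\le C(KM)^{d/(s+d)}\,\frac{\log L}M\le\frac{\log L}{100}.
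\end{equation}
At most $M_1=4^sKM$ particles in $B(z,R)$ have $a_i\le4b$. So each component of the union of the closed balls of radius $2b$ about the particles in $B(z,R)$ has diameter at most $4M_1b$. Set $b_*=20M_1b$. By \eqref{eq:P2}, the points of $B(z,R-5)$ which are not clear have volume at most $C(\log L)^{d/(s+d)-d/s}=o(1)$.

No single component encloses a clear point. We now use the Phragm\'en--Brouwer property: in the sphere $S^d$ with $d\ge2$, a finite union of disjoint closed sets separates two points only if one of the sets does \cite[Chapter~II]{Wi}. Take one set to be the exterior of $B(z,R-4)$ together with the components that meet it, and take the others to be the remaining components. It follows that all clear points of $B(z,R-5)$ lie in one component $O$ of
\[
\{y\in B(z,R-4):\dist(y,\omega)>2b\}.
\]

Cover $O$ by at most $Cb^{-d}$ balls of radius $b/4$ centered in $O$. The concentric balls of radius $b$ form a connected family, linked by overlaps of volume at least $cb^d$. On these balls $\kappa\le\pl$, and $e^W\le L^{1/100}$ by \eqref{eq:barrier}. Chaining the Poincar\'e inequalities of the balls gives a constant $\bar g$ with
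\begin{equation}\label{eq:chain}
\int_O|g-\bar g|^2\le\pl L^{1/100}\cJ_z(g).
\end{equation}
This proves (a).

For (b), move $y\in\Omega_z$ along $y_t=y+t\mathbf e$, $0\le t\le b_*/2$. The distance to a particle $x$ with $|x-y|\le b_*$ stays at least $|x-y|\vee t$, and $\varphi$ decreases near zero. All other particles stay at distance at least $b_*/2$. Thus the endpoint is clear, $\kappa(y_t)\le\pl$, and \eqref{eq:barrier} gives $e^{-W(y)}\le L^{1/50}e^{-W(y_t)}$. Integrate $|\nabla g|^2$ along the segment and over $y$. Then apply \eqref{eq:chain} at the endpoint, using $e^{-W(y)}\le e^{C_0}$.

For (c), start from any particle in a box with $S(\square)>0$. As long as possible, pass to a particle within distance $b_*$ that lies strictly further in the direction $\mathbf e$. At most $KC_K^s$ particles in $B(z,R)$ have $a_i\le b_*$. So the procedure stops within distance $KC_K^sb_*<\alpha$, at a loose particle. Each loose particle is reached from boundedly many starting particles. The last statement follows from \eqref{eq:surplus} with $A=\T$.
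\end{proof}

\subsection{Evaporation}

\begin{proof}[Proof of Theorem~\ref{thm:escape}]
Take $\delta_0,K_0,\cH$ from Lemma~\ref{lem:decomp}, and use Lemma~\ref{lem:move} with $K=2K_0$. We move a loose particle from a source to a target. A \emph{source} is an animal $A$ with $|A|\le C_3\ell^d$, where $C_3=C_3(d)$ is large. The \emph{target} at $o\in\G$ is the union of the cells whose sites lie in $B(o,J_0\ell)$. Three large constants will be chosen in the order $\beta,\beta',J_0$.

\emph{Step 1: weights.} Let $u(A,o)$ be the least $u\ge n(B(o,2J_0\ell))$ with the following property. Every site of $A^+$ can be joined to every site of the target by a path of length at most $10dL$, each site of which is within distance $5\ell$ of a site $x$ with $n(B(x,\ell))\le u$. Adding a particle changes $u(A,o)$ by at most one. Define
\begin{gather*}
v(A)=L^2\wedge\Big(\frac{|A|}{|\G|}e^{\beta S(A)-\Lambda|A|}\Big),\qquad
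v(A,o)=\frac{v(A)}{|\G|}\,e^{-\beta'(u(A,o)-\delta_0\ell^d/2)_+},\\
\Sigma=\sum_{A,o}v(A,o),\qquad h(A,o)=\frac{v(A,o)}{\tau+\Sigma}.
\end{gather*}
Then $\sum h\le1$. Adding a particle changes each $h(A,o)$ by a factor of at most $e^{2(\beta+\beta')}$, which does not depend on $J_0$.

Call $(A,o)$ \emph{effective} if $\beta S(A)\ge|A|/2$ and $u(A,o)\le\delta_0\ell^d$. The pairs violating the first condition contribute at most $\sum_{k\ge1}e^{-k/2}\le2$ to $\Sigma$. There are at most $L^C$ sources, so for large $\beta'$ the pairs violating the second condition contribute at most $1$. Setting
\[
\Theta=\one_{\cH^c}\sum_{(A,o)\text{ effective}}h(A,o),
\]
we have
\begin{equation}\label{eq:Theta}
\sum_{A,o}h(A,o)\le\Theta+\frac3\tau+\one_\cH,\qquad\Theta\ge\one_{\cH^c}\frac{\Sigma-3}{\tau+\Sigma}.
\end{equation}

\emph{Step 2: $\Theta\ge1/5$ outside $\cH\cup\cG(K_0,\lambda,\tau)$.} Fix such a configuration. For small $\rho$, at least half of the sites $o$ satisfy $n(B(o,2J_0\ell))\le\delta_0\ell^d/2$. We show that for each such $o$,
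\begin{equation}\label{eq:sources}
\sum_{A:\,u(A,o)\le\delta_0\ell^d/2}v(A)\ge\tau-1 .
\end{equation}
This gives $\Sigma\ge(\tau-1)/2$, and the claim then follows from \eqref{eq:Theta}.

Suppose first that some site has $n(B(z,\ell))>\delta_0\ell^d/2$. Follow a shortest path from $o$ towards it. Let $z$ be the first such site on the path and $z'$ the preceding site. Since we are outside $\cH$, we have $n(B(z',10\ell))\le K_0\ell^d$. So there is $r\in[\ell,2\ell]$ for which the shell $B(z,r+3+\sqrt d)\setminus B(z,r)$ contains at most $C\ell^{d-1}$ particles. Let $A$ consist of the cells meeting $B(z,r)$. By \eqref{eq:surplus}, $S(A)\ge\delta_0\ell^d/5$, so $v(A)=L^2$ for large $\beta$. Paths through $z'$ show that $u(A,o)\le\delta_0\ell^d/2$. This proves \eqref{eq:sources} in this case.

Otherwise $u(A,o)\le\delta_0\ell^d/2$ for all $A$, and the configuration is $K_0$-calm. Hence $Y_\lambda>\tau$. Let $H_z>0$, attained by an animal $A_0$. Let $P$ be the set of particles which can be reached from the particles in $A_0$ by steps of length at most $3$ between particles. Let $A$ consist of $A_0$ and the cells within distance $3$ of $P$. Then $A$ is an animal with $|A|\le(\delta^{-1}+C)|P|$. Applying \eqref{eq:surplus} to the boxes that meet $P$ gives
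\[
S(A)\ge|P|/2\ge(H_z/2)\vee(c|A|).
\]
For large $\beta$, this implies $\beta S(A)-\Lambda|A|\ge\lambda H_z$.

If some such $A$ is too large to be a source, cut a spanning tree to partition it into animals with sizes in $[\ell^d,C_3\ell^d]$. One piece $A'$ has $S(A')\ge c|A'|$, so $v(A')=L^2$ for large $\beta$. If all these animals are sources, then $\sum_Av(A)\ge L^2\wedge(Y_\lambda-1)$. Either way \eqref{eq:sources} holds.

\emph{Step 3: transport.} Fix a label $i$, the configuration $\omega$ of the other particles and a pair $(A,o)$. Let $g(y)=f(\omega+y)$. Let $\Omega$ be the set of $y\in A^+$ such that $\omega+y\notin\cH$, the pair $(A,o)$ is effective for $\omega+y$, and $y$ is loose. Let $F$ be the set of points of the target at distance greater than one from $\omega$.

If $\Omega\ne\emptyset$, then $\omega$ has at most $\delta_0\ell^d$ particles in $B(o,2J_0\ell)$, so $|F|\ge c(J_0\ell)^d$. Moreover $e_z(\omega+y)\le K_0\log L$ for $y\in\Omega$ along the paths in the definition of $u(A,o)$, including their endpoints. We may take the paths self-avoiding. Use Lemma~\ref{lem:move}(a) along them and Lemma~\ref{lem:move}(b) at both ends. Since $e^{-W}\le e^{C_0}$ on $\Omega$ and $W=0$ on $F$,
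\[
\frac1{|A|}\int_\Omega g^2e^{-W}\le\frac C{(J_0\ell)^d}\,\one\{\Omega\ne\emptyset\}\int_Fg^2e^{-W}+CL^{6/5}\cJ(g).
\]

Multiply by $\mathcal Z^{-1}e^{-U(\omega)}h(A,o)$, with $h$ evaluated at $\omega$. Integrate in $\omega$ and sum over $i,A,o$. On the left, an effective pair has at least $c|A|$ loose particles in $A^+$, by Lemma~\ref{lem:move}(c). In the first term on the right, at most $\delta_0\ell^d+1$ labels contribute for a given configuration and pair. Using \eqref{eq:slice} and \eqref{eq:Theta}, we find
\[
\nu(\Theta f^2)\le CJ_0^{-d}\,\nu\Big(\Big(\Theta+\frac3\tau+\one_\cH\Big)f^2\Big)+CL^{6/5}\cE(f),
\]
where $C$ does not depend on $J_0$ or $\tau$. Choose $J_0$ so that $CJ_0^{-d}\le1/2$. Then
\[
\nu(\Theta f^2)\le\frac3\tau\nu(f^2)+\nu(\one_\cH f^2)+CL^{6/5}\cE(f).
\]
By Step 2, $\one_{\cG(K_0,\lambda,\tau)^c}\le5\Theta+\one_\cH$. Lemma~\ref{lem:decomp} completes the proof.
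\end{proof}

\subsection{Comparison in the center}

We first prove a one-particle Poincar\'e inequality with the sharp power of $L$. We write $H(y)=H_z(\omega)$ for $y\in Q_z$.

\begin{lemma}\label{lem:one}
Let $\delta$ be small depending on $d$, let $C_2\ge1$, and let $\lambda\ge dC_2$. Suppose that $\omega$ is $K$-calm and $\max_zH_z(\omega)\le2\log L$. Let $\Omega=\bigcup_z\Omega_z$, with $\Omega_z$ as in Lemma~\ref{lem:move}. Then for each $g$ there is a constant $\bar g$ such that
\[
\int_\Omega e^{C_2H}|g-\bar g|^2e^{-W}\le C\,Y_\lambda(\omega)\,L^2\cJ(g).
\]
\end{lemma}

\begin{proof}
Write $Y=Y_\lambda(\omega)\ge1$. Call $z$ \emph{occupied} if $B(z,R)$ contains a particle. An animal of $k$ occupied sites is contained in an animal with at most $Ck$ sites and at least $ck$ particles. For small $\delta$, each maximal animal $A$ of occupied sites therefore satisfies
\[
|A|\le C\min_{z\in A}H_z\le C\log L .
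\]
The \emph{hole} of $A$ is $A$ together with the sites it encloses. Two holes are nested or disjoint, and we keep only the maximal ones. Let $\partial A$ be the set of sites outside the hole whose cells touch $A$. These sites are unoccupied. Any two of them are joined by a nearest-neighbor path in $\partial A$, by Kesten's lemma on exterior boundaries; see \cite{Ti}.

Put $\tilde g_z=g_z$ outside the holes. On the hole of $A$, let $\tilde g$ be the value of $g_z$ at some fixed site of $\partial A$. Holes have diameter at most $C\log L$, so Lemma~\ref{lem:move}(a),(b) give
\[
\sum_z\int_{\Omega_z}|g-\tilde g_z|^2e^{-W}\le\pl L^{1/10}\cJ(g).
\]
Since $e^{C_2H}\le(Y|\G|)^{1/d}\le CYL$, this part is within the claimed bound. As $e^{-W}\le e^{C_0}$ on $\Omega$, it remains to bound $\sum_ze^{C_2H_z}|\tilde g_z-\bar g|^2$. We take $\bar g$ to be the mean of $\tilde g$.

On unoccupied cells $W=0$, $\kappa=1$ and every point is clear. So unoccupied nearest neighbors satisfy $|g_z-g_{z'}|^2\le C\cJ_z(g)$. At most $2d|A|$ edges leave the hole of $A$. Each joins a site of $A$ to a site of $\partial A$ which lies in no hole. On each of them the squared increment of $\tilde g$ is at most $C|A|\sum_{z\in\partial A}\cJ_z(g)$. If $H_e$ is the larger value of $H$ at the ends of an edge $e$, it follows that
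\[
\sum_e(1+H_e)^{-2}|\nabla_e\tilde g|^2\le C\cJ(g).
\]
With norms taken for normalized counting measure, the Sobolev--Poincar\'e inequality on the discrete torus reads
\[
\|\tilde g-\bar g\|_{2d/(d-1)}\le CL\|\nabla\tilde g\|_{2d/(d+1)} .
\]
Two uses of H\"older's inequality now give
\[
\sum_ze^{C_2H_z}|\tilde g_z-\bar g|^2\le CL^2\,\|e^{C_2H}\|_d\,\|(1+H)^2\|_d\,\cJ(g)\le CY^{2/d}L^2\cJ(g).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compare}]
A connected set of $k$ particles is covered by an animal of at most $C_1k$ sites, with $C_1=C_1(d)$. Take $\delta\le1/(2C_1)$, small enough for Lemma~\ref{lem:one}. On $\cG(K,\lambda,\tau)$ we have $H_z\le(d+1)\lambda^{-1}\log L$. If $\lambda\ge4(d+1)$, every cluster therefore has at most $\log L$ particles.

Consider a dissolution $q\to q'$ of a cluster of size $k$, with $q\in\cG(K,\lambda,\tau)$. We move its particles to their new positions one at a time. At each step we move the loose particle of smallest label among those that remain. It exists by Lemma~\ref{lem:move}(c), applied to the remaining particles alone, since they do not interact with any others. We use that lemma with $2K$ in place of $K$. This gives configurations $q=q^0,\dots,q^k=q'$. Each consists of a part of $q$ together with monomers, so each is $2K$-calm. Also
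\[
e^{-U(q)}\le e^{C_0(j-1)}e^{-U(q^{j-1})},\qquad(f(q)-f(q'))^2\le\sum_{j=1}^k2^j\big(f(q^{j-1})-f(q^j)\big)^2 .
\]

Fix the step $j$ and the label $i$ moved in it. Write $q^{j-1}=\omega+y$ and $q^j=\omega+y'$. Then $y,y'\in\Omega$ and $W(y')=0$. Moreover $Y_\lambda(\omega)\le\tau e^{\lambda j}$ and $\max_zH_z(\omega)\le2\log L$.

We bound the total weight of the dissolutions that produce a given $(\omega,y,y')$. The original cluster is covered by an animal $A$ containing $y$, with $|A|\le C_1k$. This animal contains at least $k-j$ particles of $\omega$, so
\[
k\le2(j+H(y)).
\]
For each $k$ there are at most $e^{\Lambda C_1k}$ choices of $A$. The density $\pi$ is at most $(2/L^d)^k$. The $k-j$ new positions not yet used contribute a volume of at most $L^{d(k-j)}$. The labels and the old positions of the $j-1$ particles already moved contribute at most
\[
\frac{(N|A|)^{j-1}}{(j-1)!}\le N^{j-1}e^{C_1k}.
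\]
These data determine $q$ and $q'$. Hence there is $C_2=C_2(d)$ such that the contribution of $(i,j)$ to $\cD(f;\cG(K,\lambda,\tau))$ is at most
\[
C(C\rho)^{j-1}\int\frac{e^{-U(\omega)}}{\mathcal ZL^d}\int_\Omega\int_\Omega e^{C_2H(y)}|g(y)-g(y')|^2e^{-W(y)-W(y')}\,dy\,dy'\,d\omega .
\]
The outer integral runs over the $2K$-calm $\omega$ satisfying the bounds above.

Take $\lambda\ge dC_2$ and insert $\bar g$ between $g(y)$ and $g(y')$. By Lemma~\ref{lem:one}, $L^{-d}$ times the double integral is at most $C\tau^2e^{2\lambda j}L^2\cJ(g)$. Sum over $i$ using \eqref{eq:slice}. The sum over $j$ converges for small $\rho$.
\end{proof}

\section{Conclusion}\label{sec:concl}

We have determined the order of the relaxation time of the periodic Lennard--Jones gas at small fixed density. The time $L^2$ needed for diffusion across the box is also sufficient for equilibration, so no compressed or jammed configuration creates a slower mode.

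The result has three main limitations. First, the density must be small, and our threshold is far from the condensation density. Lemma~\ref{lem:kinetic} holds at all densities, so an extension requires only the weighted Poincar\'e inequality. Second, the potential has finite range, as in periodic simulations with a cutoff. We do not treat the untruncated $r^{-6}$ tail or Coulomb forces, for which distant dense regions can bind a particle. The condition $s>3d$ enters in the proof of Lemma~\ref{lem:decomp}, and we do not expect it to be necessary. Third, we prove a spectral gap and not a logarithmic Sobolev inequality. The total variation bound after Corollary~\ref{cor:mix} is therefore polynomial in $N$ but is unlikely to be sharp.

\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:gap}]
We couple two copies of the jump process. A label is \emph{matched} if its cluster has the same labels and the same positions in both copies. Let $D$ be the number of unmatched labels. Give each unmatched label weight one, plus one for each copy in which it is not a monomer. Let $\Delta\le3D$ be the total weight. A move removes and creates whole clusters, so it can change only the weights of the labels it moves.

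\emph{Dissolutions.} A matched cluster of size $k$ dissolves simultaneously in both copies, and we couple its successive new positions optimally. If $D'$ of them have disagreed so far, the next one disagrees with probability at most $C(D+D')/L^d$. The expected number of new unmatched labels is thus at most $D((1+C/L^d)^k-1)\le CkD/L^d$. Together, these moves contribute at most $C\rho D$ to the drift of $\Delta$.

An unmatched label which is a monomer in both copies also moves simultaneously. It becomes matched with probability at least $1-C\rho\ge1/2$. Every other cluster dissolves in its own copy alone. This never increases $\Delta$. If the cluster is not a monomer, it lowers the weight of each of its labels by at least one. These moves contribute at most $-D/2$.

\emph{Formations.} Formations involving an unmatched label are performed in one copy alone. By \eqref{eq:rate}, those of size $k\ge2$ contribute at most
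\[
CD\sum_{k\ge2}k(C\rho)^{k-1}\le C\rho D.
\]
Those of size one do not increase $\Delta$.

Formations from $k$ matched monomers are coupled maximally. The two rate densities in \eqref{eq:form} differ for two reasons. First, a new position may be within distance one of an unmatched particle. By translation invariance, this concerns a fraction at most $CkD/L^d$ of the mass of the majorant in \eqref{eq:form}. Second, each of the $k$ volumes that normalize $\pi$ differs by at most $CD$. This changes the density by at most $CkD/L^d$ times the majorant. The contribution to the drift is therefore at most
\[
CN\sum_{k\ge1}k^2(C\rho)^{k-1}D/L^d\le C\rho D .
\]

For small $\rho$ the total drift is at most $-D/4\le-\Delta/12$. The two copies thus differ at time $t$ with probability at most $3Ne^{-t/12}$. By reversibility, the spectral measure of any bounded function of mean zero is supported in $[1/12,\infty)$.
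\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:test}]
We first work in $\R^d$, with the variable $x=(y-z)/\ell$. In this variable $D$ has volume $|D|\le\delta_0$. If $D$ is empty, take $\psi=0$. Otherwise Brenier's theorem \cite{Br} gives a convex, $1$-Lipschitz function $\psi$ on $\R^d$, with $\psi(0)=0$, whose gradient maps the uniform law on $D$ to the uniform law on the unit ball $B_1$. The absolutely continuous part of $\nabla^2\psi$ has determinant $|B_1|/|D|$ almost everywhere on $D$ \cite[Theorem~4.4]{Mc}. By the arithmetic--geometric mean inequality, for small $\delta_0$,
\[
\Delta\psi\ge d\,(|B_1|/\delta_0)^{1/d}\,\one_D\ge2m^2\one_D
\]
as measures.

Let $\langle x\rangle=(1+|x|^2)^{1/2}$ and $h=\langle x\rangle-\psi/m$. Then $|h/\langle x\rangle-1|\le1/m$. Put
\[
\Phi_0=h^{-m},\qquad\Psi_0=h^{-m-2},\qquad\M_0=\Psi_0\big[m(m+1)\nabla h\otimes\nabla h+h\nabla^2\psi\big].
\]
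Here $\M_0$ is a nonnegative matrix-valued measure, and
\[
\nabla^2\Phi_0=\M_0-m\Psi_0\,h\nabla^2\langle x\rangle,\qquad0\le h\nabla^2\langle x\rangle\le2\,\mathrm{Id}.
\]
For $|x|\ge1$ we have $|\nabla h|\ge2^{-1/2}-1/m\ge1/2$. Hence $\tr\M_0\ge m^2\Psi_0/4$ on $D\cup\{|x|\ge1\}$. Moreover $\Psi_0$ is comparable to $\langle x\rangle^{-m-2}$, uniformly in $m$, and
\[
|\nabla\Psi_0|\le Cm\Psi_0,\qquad|\nabla\Phi_0|\le Cm\langle x\rangle^{-m-1}.
\]

Now return to the variable $y$. Convolve $\Phi_0,\Psi_0,\M_0$ with the probability density proportional to $e^{-\langle y\rangle}$, and sum over the translates by $L\mathbb Z^d$. This defines $\Phi,\Psi,\M$. Property (a) is preserved by both operations. Property (c) holds because $\Psi_0\le C\langle x\rangle^{-d-1}$ and the logarithm of the kernel is $1$-Lipschitz. The pointwise bounds above give (d), together with
\[
\ell|\nabla\Psi|\le C_m\Psi,\qquad\ell|\nabla\Phi|\le C_m(1+|y-z|/\ell)^{-m-1}.
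\]

For (b), let $y\in\R^d$ lie in $D$ or outside $B(z,\ell)$. A subset of $B(y,\sqrt d)$ of volume at least $c$ then lies in the set where $\tr\M_0\ge m^2\Psi_0/4$. When $\ell\ge Cm$, the function $\log\Psi_0$ is $\frac12$-Lipschitz in $y$. So the convolution of $\tr\M_0$ at $y$ is at least $cm^2\Psi_0(y)$, and that of $\Psi_0$ is at most $C\Psi_0(y)$. Summing over translates gives (b).

Finally, (a) gives $\tr\M\le\ell^2\Delta\Phi+2dm\Psi$. Integrating by parts on $\T$,
\begin{align*}
\int\Psi^{-\theta'}(\Psi+\tr\M)&\le C_m\int\Psi^{1-\theta'}+\ell^2\int\Psi^{-\theta'-1}|\nabla\Psi||\nabla\Phi|\\
&\le C_m\int_{\R^d}(1+|y|/\ell)^{1-(1-\theta')(m+2)}\,dy .
\end{align*}
This is at most $C_m\ell^d$ once $(1-\theta')(m+2)>d+1$, which proves (e).
\end{proof}

\end{document}
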